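\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title[W$^*$-superrigidity of affine groups]{Classification and W$^*$-superrigidity of Certain Affine Groups $\mathbb{Z}^n \rtimes \Gamma$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Tr}{{\rm Tr}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\begin{abstract}
For every non-amenable subgroup $\Gamma$ of $\GL(2,\Z)$, we find all countable groups whose von Neumann algebras are stably isomorphic to that of $\Z^2 \rtimes \Gamma$. There is only one such group when $\Gamma$ is free, and there are exactly two when $\Gamma = \SL(2,\Z)$. We also show that certain arithmetic groups with property (T) are determined by their von Neumann algebras.
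\end{abstract}

\maketitle

\section{Introduction}
We study how much of an affine group $\Z^n \rtimes \Gamma$ can be recovered from its von Neumann algebra. The basic case is that of $\Z^2 \rtimes \SL(2,\Z)$ and its subgroups. We call an ICC group $G$ \emph{W$^*$-superrigid} if $L(H) \cong L(G)^t$, for a countable group $H$ and $t>0$, forces $t=1$ and $H \cong G$.

The problem has two parts. Nothing is assumed about $H$, so an abelian normal subgroup of $H$ must first be found. Once it is found, we only have an orbit equivalence between the action of $\Gamma$ on $\T^n$ and an action on an unknown compact abelian group. Cocycle superrigidity, the usual tool for such an equivalence, fails when $\Gamma$ is free.

We work with a class of subgroups of $\GL(n,\Z)$ which we call admissible (Section \ref{sec:def}). For such $\Gamma$, a free ergodic action by automorphisms of a compact abelian group $K$ can be stably orbit equivalent to the action of $\Gamma$ on $\T^n$ only if the two actions are algebraically isomorphic (Section \ref{sec:oe}). For the proof we regard the translations of $K$ as measurable maps of $\T^n$. By magnifying their second differences, we show that they are affine on sets of positive measure.

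In Section \ref{sec:rigid} we prove the main result, Theorem \ref{thm:main}. Suppose that $\Gamma$ is admissible, weakly amenable and bi-exact. If $L(H) \cong L(\Z^n \rtimes \Gamma)^t$, then $t = 1$ and $H$ is an extension of $\Gamma$ by $\Z^n$ which induces the given action. For non-amenable $\Gamma \subset \GL(2,\Z)$ the converse also holds. It follows that $\Z^2 \rtimes \Gamma$ is W$^*$-superrigid for every non-abelian free subgroup $\Gamma$, and that exactly one other group has the same factor as $\Z^2 \rtimes \SL(2,\Z)$. Lattices of $\Sp(r,1)$ give W$^*$-superrigid arithmetic groups with property (T), for which Connes' rigidity conjecture \cite{Co} therefore holds (Section \ref{sec:ex}).

Our starting point is the work of Sako \cite{Sa}, which follows \cite{Ch} and \cite{NPS}. He showed that conjugacies between twisted Bernoulli shift actions of $\Z^2 \rtimes \SL(2,\Z)$ come from isomorphisms of the underlying abelian groups. Theorem \ref{thm:oe} draws a conclusion of this kind from orbit equivalence, and contracted lines play the part of the invariant lines in his Fourier calculation. Orbit equivalence rigidity for higher rank lattices acting on tori is due to Furman \cite{Fu}. The idea of comparing an orbit equivalence with its small translates, using only spectral gap, appears in Ioana's work on profinite actions \cite{Io2}.

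Popa \cite{Po1} proved that isomorphisms between the factors $L(\Z^2 \rtimes \Gamma)$ preserve the orbit relations on $\T^2$. The uniqueness of their Cartan subalgebras was then established in \cite{Io1} and \cite{PV}. The first W$^*$-superrigid groups were constructed by Ioana, Popa and Vaes \cite{IPV}, and the first ones with property (T) by Chifan, Ioana, Osin and Sun \cite{CIOS}. These groups, like those of \cite{BV}, \cite{CI} and \cite{CDD}, are built from wreath products, wreath-like products or amalgams. We know of no earlier W$^*$-superrigid group which is arithmetic.

\section{Preparations}
\subsection{Intertwining by bimodules}
For von Neumann subalgebras $P, Q$ of a tracial von Neumann algebra $M$, we write $P \prec Q$ if $L^2(M)$ contains a non-zero $P$-$Q$-subbimodule of finite right dimension \cite[Theorem 2.1]{Po2}. In this case a corner of $P$ embeds into a corner of $Q$, and $Q' \cap M \prec P' \cap M$ \cite[Lemma 3.5]{Va}. Two Cartan subalgebras of a ${\rm II}_1$ factor which satisfy $P \prec Q$ are unitarily conjugate \cite[Theorem A.1]{Po1}.

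\subsection{Normalizers and the comultiplication}
Hyperbolic groups and lattices in simple Lie groups of rank one with finite center are weakly amenable and bi-exact. Both properties pass to subgroups and to overgroups of finite index.

\begin{proposition}[{\cite[Theorem 1.4]{PV}}]\label{prop:PV}
Let $\Gamma$ be weakly amenable and bi-exact, and let $M = Q \rtimes \Gamma$ be a tracial crossed product. Let $P$ be an amenable von Neumann subalgebra of a corner of $M$. Then either $P \prec Q$, or the normalizer of $P$ generates an algebra which is amenable relative to $Q$.
\end{proposition}

For a countable group $H$, we denote by $v_h$ the canonical unitaries of $L(H)$. The comultiplication $\Delta \colon L(H) \to L(H) \otimes L(H)$ is given by $\Delta(v_h) = v_h \otimes v_h$. We write $C_H(\Sigma)$ for the centralizer of a subgroup $\Sigma$.

\begin{proposition}\label{prop:comult}
Let $H$ be a non-amenable ICC group and let $P, Q$ be von Neumann subalgebras of $M = L(H)$.
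\begin{enumerate}
\item If $Q$ is amenable, then $\Delta(M)$ is not amenable relative to $M \otimes Q$.
\item If $\Delta(P) \prec M \otimes Q$, then there is a decreasing sequence of subgroups $\Sigma_k \subset H$ such that $P \prec L(\Sigma_k)$ for all $k$ and $Q' \cap M \prec L(\bigcup_k C_H(\Sigma_k))$.
\end{enumerate}
\end{proposition}

The first claim is \cite[Proposition 7.2]{IPV}, combined with the transitivity of relative amenability. The second is \cite[Theorem 4.1]{DHI}, and it rests on the ultrapower technique of \cite{Io1}.

\subsection{Two results on groups}
The FC-center of a group consists of the elements with finite conjugacy class. The amenable radical is the largest amenable normal subgroup.

\begin{proposition}[\cite{Ka}, \cite{Sm}]\label{prop:typeI}
If $L(N)$ has a non-zero abelian projection, then the FC-center of $N$ has finite index in $N$ and has finite commutator subgroup. In particular $N$ is amenable.
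\end{proposition}

\begin{proposition}[\cite{BDL}]\label{prop:IRS}
A random amenable subgroup of a countable group, whose distribution is invariant under conjugation, lies almost surely in the amenable radical.
\end{proposition}

\subsection{Measure preserving actions}
We write $|E|$ for the measure of a set $E$ and ignore null sets. A \emph{stable orbit equivalence} between two ergodic probability measure preserving actions is a measure scaling bijection $\theta \colon U \to U'$ between non-null subsets which identifies the restricted orbit relations. Its \emph{index} is $|U|/|U'|$. Strong ergodicity is preserved by stable orbit equivalence.

We fix a free ultrafilter $\omega$ on $\mathbb{N}$. For a probability space $Z$, let $\bZ$ be its ultrapower with the Loeb measure. A sequence of measurable maps $F_j \colon Z \to \R^n$ defines a measurable map $(z_j) \mapsto \lim_\omega F_j(z_j)$ from $\bZ$ to $\R^n \cup \{\infty\}$. The constant sequences embed $L^\infty(Z)$ into $L^\infty(\bZ)$. A strongly ergodic action on $Z$ induces an ergodic action on $\bZ$.

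\begin{lemma}\label{lem:rec}
Let $T$ preserve a finite measure and let $F$ be a measurable $\R^n$-valued function. If some iterate of the operator $F \mapsto F \circ T - F$ annihilates $F$, then $F \circ T = F$.
\end{lemma}

\begin{proof}
For almost every $z$, the sequence $F(T^k z)$ is a polynomial in $k$. It has a bounded subsequence by Poincar\'e recurrence, so it is constant.
\end{proof}

\section{Definition of admissible groups}\label{sec:def}
We put $V = \R^n$ and $X = \T^n = V/\Z^n$, with $n \geq 2$. For $\Gamma \subset \GL(n,\Z)$, let $S$ be the identity component, as a Lie group, of the Zariski closure of $\Gamma$ in $\GL(n,\R)$.

\begin{definition}
The group $\Gamma$ is {\rm admissible} if $S$ is semisimple without compact factors, $S$ acts irreducibly on $V$, and $\Sym^2 V$ has no $S$-invariant subspace of dimension $n$.
\end{definition}

This condition is preserved by the inverse transpose. If $S = \SL(n,\R)$, then $\Sym^2 V$ is irreducible of dimension greater than $n$, so $\Gamma$ is admissible. This covers every non-amenable subgroup of $\GL(2,\Z)$. By complete reducibility, admissibility also excludes $S$-invariant subspaces of codimension $n$ in $\Sym^2 V$.

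\begin{lemma}\label{lem:adm}
Let $\Gamma$ be admissible.
\begin{enumerate}
\item Let $E$ be a finite dimensional algebraic representation of $\GL(n,\R)$. Every $\Gamma$-invariant probability measure on $E$, or on a Grassmannian of $E$, is carried by the $S$-fixed points.
\item No finite union of proper subspaces of $V$ contains a non-zero $\Gamma$-orbit.
\item There are $g_0 \in \Gamma$ and a line $\xi_0 \subset V$ such that $g_0^k v \to 0$ for all $v \in \xi_0$ as $k \to \infty$.
\item The action of $\Gamma$ on $X$ is essentially free and ergodic.
\end{enumerate}
\end{lemma}

\begin{proof}
The spaces in (1) embed equivariantly into projective spaces. The stabilizer of a probability measure on a real projective space is algebraic, and it acts on the support through a compact group (see \cite[Section 3.2]{Zi} and \cite{Sh}). The stabilizer thus contains $S$, which has no non-trivial compact quotient.

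A finite union of subspaces which contains $\Gamma v$ also contains the connected analytic manifold $Sv$. One of the subspaces then contains $Sv$, and irreducibility gives (2).

Suppose that all eigenvalues of all elements of $\Gamma$ have modulus one. Then the trace takes finitely many values on $\Gamma$, so it is constant on $S$. This is impossible, since $S$ contains non-trivial diagonalizable elements with positive eigenvalues. As the determinants are $\pm 1$, some element has an eigenvalue of modulus less than one. This proves (3).

A non-trivial automorphism of $X$ fixes a null set. By (2), applied to the transposed group, all non-trivial characters of $X$ have infinite orbits. This proves (4).
\end{proof}

We denote by $\Xi$ the $\Gamma$-orbit of the line $\xi_0$. The lines of $\Xi$ span $V$, and each of them is contracted by a conjugate of $g_0$.

\section{Classification up to stable orbit equivalence}\label{sec:oe}
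In this section we prove the following theorem. Weak amenability and bi-exactness are not needed for it.

\begin{theorem}\label{thm:oe}
Let $\Gamma \subset \GL(n,\Z)$ be admissible. Let a countable group $\Lambda$ act by automorphisms on a compact metrizable abelian group $K$, essentially freely and ergodically. Suppose that $\theta \colon U \to U'$ is a stable orbit equivalence from the action of $\Gamma$ on $X$ to the action of $\Lambda$ on $K$. Then $\theta$ has index one, and there is an isomorphism of compact groups $K \cong \T^n$ which carries $\Lambda$ onto $\Gamma$.
\end{theorem}

We first set up the notation. By ergodicity there is a finite-to-one measurable map $X \to U$ which is the identity on $U$ and moves each point within its orbit. Its composition with $\theta$ is a map $p \colon X \to K$. In the same way we extend $\theta^{-1}$ to $q \colon K \to X$. Define cocycles $\alpha$ and $\beta$ by
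\[
p(gx) = \alpha(g,x)\, p(x), \quad q(\lambda y) = \beta(\lambda,y)\, q(y), \qquad g \in \Gamma,\ \lambda \in \Lambda.
\]
Let $\Gamma$ act on $Z = X \times K$ by $g(x,y) = (gx, \alpha(g,x) y)$. The map $(x,y) \mapsto (\theta(x), y)$ from $U \times K$ to $U' \times K$ is a stable orbit equivalence between this action and the diagonal action of $\Lambda$ on $K \times K$.

Let $f \colon Z \to [0,1)^n$ be the lift of the map $(x,y) \mapsto q(p(x) + y)$. Since $\Lambda$ acts by automorphisms, we have
\begin{equation}\label{eq:f}
f(gz) = \delta(g,z) f(z) + \nu(g,z),
\end{equation}
where $\nu(g,z) \in \Z^n$ and $\delta(g,(x,y)) = \beta(\alpha(g,x), p(x)+y) \in \Gamma$. For almost every $z$, the map $g \mapsto \delta(g,z)$ is finite-to-one.

The next proof uses a form of the microlocal defect measures of \cite{Ge}.

\begin{lemma}\label{lem:se}
The action of $\Gamma$ on $Z$ is strongly ergodic.
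\end{lemma}

\begin{proof}
It suffices to show that $\widehat K \setminus \{1\}$ has no $\Lambda$-invariant mean. Indeed, $(\widehat K \times \widehat K) \setminus \{1\}$ then has none either. The diagonal action on $K \times K$ then has spectral gap, and hence is strongly ergodic.

Suppose that $d\chi$ is an invariant mean. It vanishes on finite sets, because all orbits in $\widehat K \setminus \{1\}$ are infinite by ergodicity. The unimodular functions $u_\chi = \chi \circ p$ tend weakly to zero in $L^2(X)$ as $\chi \to \infty$. For $\psi \in C(\mathbb{P}(\R^n))$, let $M_\psi$ be the Fourier multiplier on $L^2(X)$ with symbol $\psi([l])$ at $l \in \Z^n \setminus \{0\}$ and symbol $0$ at $l = 0$. The formula
\[
\mu(\psi) = \int \langle M_\psi u_\chi, u_\chi \rangle \, d\chi
\]
defines a probability measure on $\mathbb{P}(\R^n)$.

The commutator of $M_\psi$ with a trigonometric polynomial is compact. Approximating $1_E$ in the $2$-norm, we get for every measurable $E \subset X$
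\begin{equation}\label{eq:loc}
\sup_{\|w\|_\infty \leq 1} \left| \langle M_\psi (1_E u_\chi), w \rangle - \langle M_\psi u_\chi, 1_E w \rangle \right| \to 0 \qquad (\chi \to \infty).
\end{equation}
Fix $g \in \Gamma$ and put $E_\lambda = \{x \mid \alpha(g,x) = \lambda\}$. On $E_\lambda$ we have $u_\chi \circ g = u_{\chi \circ \lambda}$. By (\ref{eq:loc}) and the invariance of the mean,
\[
\int \langle M_\psi (1_{E_\lambda} (u_\chi \circ g)), u_\chi \circ g \rangle \, d\chi = \int \langle M_\psi u_\chi, 1_{E_\lambda} u_\chi \rangle \, d\chi .
\]
Sum this over an increasing sequence of finite sets exhausting $\Lambda$. The left side tends to $\mu(\psi \circ g^T)$ and the right side to $\mu(\psi)$. Thus $\mu$ is invariant under the transposed group, contrary to Lemma \ref{lem:adm} (1).
\end{proof}

\begin{lemma}\label{lem:field}
Let $W(z) \subset V$ be a measurable field of subspaces on the ultrapower $\bZ$ such that $W(gz) = \delta(g,z) W(z)$ for all $g \in \Gamma$. Then $W = 0$ almost everywhere or $W = V$ almost everywhere.
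\end{lemma}

\begin{proof}
The dimension of $W$ is a constant $d$ by Lemma \ref{lem:se}. Suppose that $0<d<n$. The conditional distribution of $W$ over $L^\infty(Z)$ is a $\delta$-equivariant map $\sigma$ from $Z$ to the probability measures on the Grassmannian of $d$-planes.

Restrict $\sigma$ to $U \times K$ and use the coordinates $y' = \theta(x)$, $w = \theta(x) + y$. Then
\[
\sigma(\lambda y', \lambda w) = \beta(\lambda, w)\, \sigma(y', w)
\]
whenever $y', \lambda y' \in U'$. This formula extends $\sigma$ to $K \times K$. Integration over $y'$ gives a $\beta$-equivariant map on $K$. We transport its restriction to $U'$ by $\theta^{-1}$, and extend the result to a $\Gamma$-equivariant map on $X$. The integral of this map is a $\Gamma$-invariant probability measure on the Grassmannian, contrary to Lemma \ref{lem:adm} (1).
\end{proof}

A \emph{test} is a formal sum $m = \sum_{i=1}^{n+2} c_i [t_i]$, with $c_i \in [-1,1]$ and $t_i \in V$, such that $\sum c_i = 0$ and $\sum c_i t_i = 0$. Its \emph{size} is $\max |t_i|$. We put
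\[
f_m(x,y) = \sum_i c_i f(x + t_i, y).
\]
These functions measure the failure of $f$ to be affine in the first variable.

\begin{proposition}\label{prop:affine}
There is $\tau > 0$ such that $|\{f_m = 0\}| \geq 1/2$ for every test $m$ of size at most $\tau$.
\end{proposition}

\begin{proof}
Let $\varepsilon \in (0,1/2)$ be a constant depending only on $n$, which will be fixed in Step 2. Let $r_j$ be the infimum of all $r>0$ such that $|\{|f_m| > r\}| \leq \varepsilon$ for every test of size at most $1/j$. If some $r_j$ is zero, we are done. We assume that all $r_j$ are positive and derive a contradiction.

Let $\cO$ be the ring of bounded real sequences, two sequences being identified when they agree on a set in $\omega$. The additive group $Y = \cO^n$ acts on $\bZ$ by the measure preserving maps
\[
t \cdot (x_j, y_j)_j = (x_j + t_j/j,\ y_j)_j.
\]
In the commutative group ring $R = \cO[Y]$ we write $\partial_t = [t] - 1$. Let $I \subset R$ be the ideal of all $\sum c_i [t_i]$ with $\sum c_i = 0$ and $\sum c_i t_i = 0$. For such an element $m$, we define $\Phi(m) \colon \bZ \to V \cup \{\infty\}$ by
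\[
\Phi(m)(z) = \lim_\omega \frac{1}{r_j} \sum_i c_{i,j}\, f(x_j + t_{i,j}/j,\ y_j).
\]
Wherever its values are finite, $\Phi$ is additive and $\Phi(cm) = (\lim_\omega c) \Phi(m)$. We also have $\Phi([t]m) = \Phi(m) \circ t$.

For fixed $g$, the functions $\alpha$, $\delta$ and $\nu$ take countably many values. They are therefore unchanged by a small translation of $x$, outside a set of small measure. So (\ref{eq:f}) and $\sum c_i = 0$ give
\begin{equation}\label{eq:equiv}
\Phi(gm)(gz) = \delta(g,z)\, \Phi(m)(z), \qquad g \in \Gamma,\ m \in I,
\end{equation}
where $gm = \sum c_i [g t_i]$.

We call $m \in I$ \emph{short} if it involves at most $n+2$ elements of $Y$. We call it \emph{normalized} if it is represented by a sequence of tests of size at most $1$. The choice of $r_j$ has two consequences:
\begin{itemize}
\item[(a)] $|\{|\Phi(m)| > 2\}| \leq \varepsilon$ for every normalized $m$;
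\item[(b)] $|\{\Phi(m) \neq 0\}| \geq \varepsilon$ for some normalized $m$.
\end{itemize}
We shall contradict (b).

\medskip\noindent\emph{Step 1: a uniform estimate.}
Choose a basis $a_1, \dots, a_n$ of $V$, with each $a_i$ on a line of $\Xi$ and $|a_i| \leq 1/2$. For $s \in \cO$, put $\ell_i(s) = \partial_{s a_i} - s \partial_{a_i} \in I$. For $t = \sum s_i a_i \in Y$ we have
\[
[t] = \prod_i \left(1 + s_i \partial_{a_i} + \ell_i(s_i)\right).
\]
Expanding the product expresses $[t] - 1 - \sum s_i \partial_{a_i}$ through translates of the elements $\ell_i(s_i)$ and $\partial_{a_i}\partial_{a_k}$. In a combination $\sum c_l [t_l] \in I$, the terms $1 + \sum s_i \partial_{a_i}$ cancel. Hence there is $C = C(n)$ with the following property.
\begin{itemize}
\item[$(*)$] Every $m \in I$ is an $\cO$-linear combination of translates of elements $\ell_i(s)$ and $\partial_{a_i} \partial_{a_k}$. If $m$ is short, at most $C$ terms are needed.
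\end{itemize}

Let $B(m) = \{\Phi(m) = \infty\}$. Its measure does not change when we translate $m$, multiply it by a non-zero real number, or apply an element of $\Gamma$. The element $\partial_{a_i}\partial_{a_k}$ is normalized. The element $\ell_i(s)$ becomes normalized after we apply a high power of an element contracting $a_i$ and divide by a constant. So (a) and $(*)$ give
\begin{equation}\label{eq:uniform}
|B(m)| \leq C \varepsilon \quad \text{for every short } m \in I.
\end{equation}

\medskip\noindent\emph{Step 2: every $\Phi(m)$ is finite almost everywhere.}
We take $\varepsilon$ so small that $(n+4) C \varepsilon < 1$. The argument is a variant of the self-correction of \cite{BLR}. By $(*)$ we may assume that $m = \sum_{i=1}^{n+2} c_i [t_i]$ is short. Consider the divisible abelian group
\[
Y_c = \left\{ u \in Y^{n+2} \ \Big| \ \sum c_i u_i = 0 \right\}.
\]
It is $\Gamma$-invariant and contains $t = (t_i)$. Writing $m(u) = \sum c_i [u_i]$, we have
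\begin{equation}\label{eq:blr}
m = 2 m(t+u) - m(t+2u) + \sum_i c_i [t_i] \partial_{u_i}^2, \qquad u \in Y_c.
\end{equation}

Each invariant mean on $Y_c$ averages the function
\[
u \mapsto \left( 1_{B(m(u))},\ 1_{B(m(2u))},\ 1_{B(\partial_{u_1}^2)}, \dots, 1_{B(\partial_{u_{n+2}}^2)} \right)
\]
to an element of $L^2(\bZ)^{n+4}$. These averages form a weakly compact convex set, which is $\Gamma$-invariant by (\ref{eq:equiv}). Its element of minimal norm is fixed by $\Gamma$. The coordinates of this element are constants by Lemma \ref{lem:se}, and they are at most $C\varepsilon$ by (\ref{eq:uniform}).

By (\ref{eq:blr}), the function $1_{B(m)}$ is dominated by the sum of the indicator functions belonging to the $n+4$ terms on the right. We average over $u$ with the mean just found. Since $t$ and $t/2$ lie in $Y_c$, we get $1_{B(m)} \leq (n+4) C \varepsilon < 1$. So $B(m)$ is null.

It follows that
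\begin{equation}\label{eq:tight}
\text{the family } \{\Phi(m) \mid m \text{ normalized}\} \text{ is bounded in measure.}
\end{equation}
Suppose not. Then there is $\eta > 0$ with the following property: for every $D$, and for all $j$ in a set of $\omega$, some test $m_j$ of size at most $1/j$ satisfies $|\{|f_{m_j}| > D r_j\}| > \eta$. A diagonal choice of these tests gives a normalized $m$ with $|B(m)| \geq \eta$, which is impossible.

\medskip\noindent\emph{Step 3: second differences along a contracted line lie in a proper subspace.}
For $\xi \in \Xi$, let $V_\xi(z)$ be the smallest measurable field of subspaces of $V$ which contains, almost everywhere, each of the functions
\[
\Phi([t] \partial_a^2), \qquad t \in Y,\ a \in \cO \xi.
\]
It is spanned by countably many of them. It is $Y$-invariant, and it satisfies $V_{g\xi}(gz) = \delta(g,z) V_\xi(z)$.

We claim that $V_\xi \neq V$ almost everywhere. Let $F(z)$ be a square matrix whose columns are $n$ of the functions above, and let $g$ contract $\xi$. By (\ref{eq:equiv}), each column of $\delta(g^k, z) F(z)$ has the same distribution as some $\Phi(\partial_{g^k a}^2)$. These matrices are therefore bounded in measure as $k \to \infty$, by (\ref{eq:tight}). On the other hand $\|\delta(g^k,z)\| \to \infty$ in measure, because $\delta(\cdot,z)$ is finite-to-one. So $F(z)$ is singular almost everywhere, and the claim follows.

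\medskip\noindent\emph{Step 4: every $\Phi(m)$ is $Y$-invariant.}
Let $P$ run over the finite unions of proper subspaces of $V$ spanned by lines of $\Xi$. This is a countable directed family. Put
\[
W(z) = \bigcup_P \ \bigcap_{\xi \in \Xi,\ \xi \not\subset P} V_\xi(z).
\]
As $V$ is finite dimensional, this directed union equals one of its members. So $W(z)$ is a proper subspace, by Lemma \ref{lem:adm} (2) and Step 3. The field $W$ is equivariant, and Lemma \ref{lem:field} gives $W = 0$.

For almost every $z$ we can therefore choose finite sets $\Xi_1, \dots, \Xi_n \subset \Xi$, one after another, such that
\begin{equation}\label{eq:zero}
\bigcap_{\xi \in \Xi_i} V_\xi(z) = 0, \qquad i = 1, \dots, n,
\end{equation}
and no line of $\Xi_i$ lies in a proper subspace spanned by lines of the earlier sets. Any choice of one line from each $\Xi_i$ then spans $V$. There are countably many such systems. We fix one of them and work on the $Y$-invariant set $E \subset \bZ$ where (\ref{eq:zero}) holds.

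Let $J$ be the ideal of all $r \in R$ such that $\Phi(rm) = 0$ on $E$ for all $m \in I$. If $a \in \cO\xi$ and $r \in R$, then $\Phi(\partial_a^2 r)$ takes its values in $V_\xi$. So (\ref{eq:zero}) shows that
\[
\prod_{\xi \in \Xi_i} \partial_{a_\xi}^2 \in J \quad \text{for all choices of } a_\xi \in \cO\xi.
\]
Let $\mathfrak{p} \supset J$ be a prime ideal. Each $\Xi_i$ must contain a line $\xi$ such that $\partial_a \in \mathfrak{p}$ for all $a \in \cO\xi$. The set $\{a \in Y \mid \partial_a \in \mathfrak{p}\}$ is a subgroup, so it is all of $Y$. Since $\mathfrak{p}$ was arbitrary, every $\partial_a$ has a power in $J$. By Lemma \ref{lem:rec}, we get $\Phi(m) \circ a = \Phi(m)$ on $E$.

\medskip\noindent\emph{Step 5: $\Phi$ vanishes.}
Put $Q(s,t) = \Phi(\partial_s \partial_t)$ for $s,t \in Y$. We have $\partial_{s+s'} = \partial_s + \partial_{s'} + \partial_s \partial_{s'}$, so Step 4 shows that $Q$ is additive in each variable. By (\ref{eq:tight}) and $Q(s,t) = Q(ks,t)/k$, it is continuous for convergence in measure. Hence
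\[
Q(s,t)(z) = Q_z\left(\lim_\omega s,\ \lim_\omega t\right)
\]
for a measurable family of linear maps $Q_z \colon \Sym^2 V \to V$. By (\ref{eq:equiv}) we have $Q_{gz}(gs,gt) = \delta(g,z) Q_z(s,t)$.

By Lemma \ref{lem:field}, the image of $Q_z$ is either $0$ or $V$. In the second case the kernel of $Q_z$ has codimension $n$, and its distribution is $\Gamma$-invariant. The kernel is then $S$-invariant by Lemma \ref{lem:adm} (1), which admissibility excludes. So $Q = 0$.

It follows that $s \mapsto \Phi(\ell_i(s))$ is additive on $\cO$. This map vanishes at $s=1$, hence at all rational $s$. By (\ref{eq:tight}) it is continuous in measure, so it vanishes identically. Now $(*)$ gives $\Phi = 0$ on $I$, which contradicts (b).
\end{proof}

We divide the proof of the theorem into two halves. In the first we show that $K$ is a torus of dimension $n$, and that $p$ is analytic on a non-null set.

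\begin{proof}[Proof of Theorem \ref{thm:oe}, first half]
We may assume $\tau < 1$. Let $e_1, \dots, e_n$ be the standard basis, and let $t = \tau \sum s_i e_i$ with $s_i \geq 0$ and $\sum s_i \leq 1$. By Proposition \ref{prop:affine}, the equation
\[
f(x+t,y) = f(x,y) + \sum_i s_i \left( f(x + \tau e_i, y) - f(x,y) \right)
\]
holds on at least half of $Z$. By Fubini's theorem we can fix $x$ so that it holds for a non-null set of pairs $(t,y)$.

The maps $p$ and $q$ are injective and measure scaling on the pieces of countable partitions. We pass to suitable pieces, and let $\phi$ be a lift of the inverse of $p$ and $\phi'$ a lift of $q$. These are bounded, injective, measure scaling maps from non-null subsets of $K$ into $V$. There are affine maps $A_y$ of $V$ such that
\begin{equation}\label{eq:chart}
\phi'(w+y) = A_y \phi(w)
\end{equation}
for all $(w,y)$ in a non-null measurable subset of $K \times K$. Let $D_y$ be the section of this subset at $y$. If $D_y$ is non-null, then $A_y$ is invertible, because its image contains a non-null set.

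The measure algebra of $K$ is separable. So there are non-null sets $D, D' \subset K$, with $D$ in the domain of $\phi$, such that $|D_y \triangle D| < |D|/100$ for all $y \in D'$. Choose a neighborhood $\mathcal{N}$ of $0$ in $K$, contained in $D' - D'$, such that $|D \triangle (D-s)| < |D|/100$ for all $s \in \mathcal{N}$.

Write $s \in \mathcal{N}$ as $y - y'$ with $y, y' \in D'$, and put $b_s = A_{y'}^{-1} A_y$. By (\ref{eq:chart}), the conditions
\begin{equation}\label{eq:b}
w + s \in D, \qquad \phi(w+s) = b_s \phi(w)
\end{equation}
hold for more than nine tenths of the points $w \in D$. Two affine maps which agree on a non-null set are equal. So (\ref{eq:b}) determines $b_s$, and $b_{s+s'} = b_s b_{s'}$ whenever $s, s', s+s' \in \mathcal{N}$. Translation is continuous in measure, so $b_s \to {\rm id}$ as $s \to 0$. If $b_s = {\rm id}$, then $s = 0$ by the injectivity of $\phi$.

Thus $b$ is a continuous local homomorphism with trivial kernel from $K$ to the affine group of $V$. It follows that $K$ has no small subgroups, so it is a Lie group. Its identity component is open and $\Lambda$-invariant. By ergodicity, $K$ is a torus $\T^d$.

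Continuous local homomorphisms of Lie groups are analytic. By Fubini's theorem there is $w_0$ such that $\phi(w_0 + s)$ agrees with the analytic function $b_s \phi(w_0)$ on a non-null set of $s$. Since $\phi$ is injective and measure scaling, the generic rank of this function equals both $d$ and $n$. Hence $K = \T^n$, and $p$ agrees with an analytic local diffeomorphism on a non-null set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:oe}, second half]
We now regard $\Lambda$ as a subgroup of $\GL(n,\Z)$. By ergodicity and the equation $p(gx) = \alpha(g,x) p(x)$, the torus $X$ is a countable union of sets on which $p$ agrees with analytic local diffeomorphisms. Two such maps have the same derivatives at the density points of the set where they agree. So
\[
\kappa(x) = Dp(x)^{-1} D^2 p(x) \in {\rm Hom}(\Sym^2 V, V)
\]
is defined almost everywhere, and it satisfies $\kappa(gx)(gu,gv) = g \kappa(x)(u,v)$. By Lemma \ref{lem:adm} (1), almost every $\kappa(x)$ is $S$-equivariant. If it were non-zero it would be surjective, which admissibility excludes. Hence $\kappa = 0$.

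Therefore $\theta$ agrees with an invertible affine map $A$ of $V$, modulo $\Z^n$, on a non-null set $E \subset V$ lying over $U$. Let $G = \Z^n \rtimes \Gamma$ and $G' = \Z^n \rtimes \Lambda$ act on $V$ by affine maps, and put $G_0 = G \cap A^{-1} G' A$.

Suppose that $\gamma \in G$ and that $E \cap \gamma E$ is non-null. Then $A \gamma A^{-1}$ agrees with an element of $G'$ on a non-null set, so $\gamma \in G_0$. Since $G$ is ergodic on $V$, the rule $\pi(x) = \gamma G_0$ for $x \in \gamma E$ defines a $G$-equivariant map $\pi \colon V \to G/G_0$.

The condition $\pi(x+t) = \pi(x)$ depends only on the image of $x$ in $X$. Let $c(t)$ be the measure of the subset of $X$ where it holds. Then $c(gt) = c(t)$ for $g \in \Gamma$, and $c(t) \to 1$ as $t \to 0$. So $c = 1$ on all lines of $\Xi$. The set $\{c = 1\}$ is a group, hence it equals $V$. Thus $\pi$ is constant, which means that $A G A^{-1} \subset G'$.

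Conversely, let $\gamma' \in G'$. By ergodicity there is $\gamma \in G$ such that $\gamma'' = A \gamma A^{-1} \gamma'$ maps a non-null subset of $AE$ into $AE$. Since $\theta^{-1}$ also preserves orbits, we get $\gamma'' \in A G A^{-1}$ as before. Hence $A G A^{-1} = G'$.

Comparing the translation subgroups, we see that the linear part $T$ of $A$ lies in $\GL(n,\Z)$. Moreover $T \Gamma T^{-1} = \Lambda$. The index of $\theta$ is $|\det T|^{-1} = 1$.
\end{proof}

\section{Comultiplication and rigidity arguments}\label{sec:rigid}
In this section we find the abelian normal subgroup to which Theorem \ref{thm:oe} will be applied. The projections $z_\Sigma$ in the next proof are modelled on those of \cite{HPV}.

\begin{lemma}\label{lem:radical}
Let $H$ be an ICC group and let $A$ be a Cartan subalgebra of $M = L(H)$. If $A \prec L(\Sigma)$ for a subgroup $\Sigma \subset H$, then $C_H(\Sigma)$ lies in the amenable radical of $H$.
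\end{lemma}

\begin{proof}
We first observe that $C_H(\Sigma)$ is amenable whenever $A \prec L(\Sigma)$. Indeed, passing to relative commutants gives $L(C_H(\Sigma)) \prec A$, and Proposition \ref{prop:typeI} applies.

For any subgroup $\Sigma$, let $e_\Sigma$ be the projection of $L^2(M)$ onto the closed span of all $A$-$L(\Sigma)$-subbimodules of finite right dimension. This span is invariant under left multiplication by the normalizer of $A$, hence by $M$. So $e_\Sigma$ is right multiplication by a projection $z_\Sigma \in M$. We have $z_{h \Sigma h^{-1}} = v_h z_\Sigma v_h^*$, and $z_\Sigma \neq 0$ if and only if $A \prec L(\Sigma)$. We claim that
\begin{equation}\label{eq:z}
z_\Sigma z_{\Sigma'} = z_{\Sigma \cap \Sigma'}.
\end{equation}

For $\Omega \subset H$, let $P_\Omega$ be the projection onto $\ell^2(\Omega)$. Using an invariant mean on the abelian group $\mathcal{U}(A)$, put $T_\Omega = \int a^* P_\Omega a \, da$. These operators commute with $A$ and are finitely additive in $\Omega$.

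Let $\Tr$ be the canonical trace on the commutant of the right action of $L(\Sigma)$. For finite $F \subset H$, the contraction $T_{F\Sigma}$ belongs to this commutant and has finite trace. Therefore $T_{F\Sigma} \leq e_\Sigma$. If $e$ is the projection onto a subbimodule of finite right dimension, then
\[
\Tr(e(1 - T_{F\Sigma})) = \Tr(e(1 - P_{F\Sigma})) \to 0
\]
as $F$ increases to $H$. Hence $e_\Sigma = \sup_F T_{F\Sigma}$.

Now write $T_\Omega = T_{\Omega \cap F\Sigma} + T_{\Omega \setminus F\Sigma}$ and let $F$ increase. The limit of the first term is at most $e_\Sigma$, and the limit of the second is at most $1 - e_\Sigma$. So $T_\Omega e_\Sigma = \sup_F T_{\Omega \cap F\Sigma}$. Take $\Omega = F' \Sigma'$ with $F'$ finite. The sets $F'\Sigma' \cap F\Sigma$ are finite unions of left cosets of $\Sigma \cap \Sigma'$, and they exhaust $H$. This proves (\ref{eq:z}).

Let $\Sigma$ be as in the statement. By (\ref{eq:z}), the projections $z_{h\Sigma h^{-1}}$ commute. Their joint distribution with respect to the trace defines a random subset $\Omega \subset H$. It is invariant in distribution under left translation, and it contains the identity with positive probability.

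Let $N_\Omega$ be the subgroup generated by the groups $h C_H(\Sigma) h^{-1}$ with $h \in \Omega$. Almost surely, every finite $F \subset \Omega$ satisfies $\prod_{h \in F} z_{h \Sigma h^{-1}} \neq 0$. By (\ref{eq:z}) and the first paragraph, the centralizer of $\bigcap_{h \in F} h \Sigma h^{-1}$ is then amenable. So $N_\Omega$ is almost surely amenable. Its distribution is invariant under conjugation, and it contains $C_H(\Sigma)$ with positive probability. Proposition \ref{prop:IRS} completes the proof.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Gamma \subset \GL(n,\Z)$ be admissible, weakly amenable and bi-exact. Suppose that $L(H) \cong L(\Z^n \rtimes \Gamma)^t$ for a countable group $H$ and some $t>0$. Then $t = 1$, and there is an exact sequence
\[
1 \longrightarrow \Z^n \longrightarrow H \longrightarrow \Gamma \longrightarrow 1
\]
which induces the given action of $\Gamma$ on $\Z^n$. In particular, $\Z^n \rtimes \Gamma$ is W$^*$-superrigid if $H^2(\Gamma, \Z^n) = 0$.
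\end{theorem}

\begin{proof}
We have $L(\Z^n \rtimes \Gamma) = L^\infty(X) \rtimes \Gamma$, where $\Gamma$ acts on $X$ through the inverse transpose. This is a non-amenable ${\rm II}_1$ factor by Lemma \ref{lem:adm}. So $H$ is non-amenable and ICC.

Write $M = L(H)$ as a corner of $(M_k(\C) \otimes L^\infty(X)) \rtimes \Gamma$, cut by a projection of $\C^k \otimes L^\infty(X)$. Let $A \subset M$ be the corresponding Cartan subalgebra. By ergodicity, intertwining into $M_k(\C) \otimes L^\infty(X)$ is equivalent to intertwining into $A$. The same is true after tensoring with $M$.

The algebra $\Delta(A)$ is abelian, and its normalizer generates an algebra containing $\Delta(M)$. We apply Proposition \ref{prop:PV} in the second tensor factor of $M \otimes M$. Together with Proposition \ref{prop:comult} (1), it gives $\Delta(A) \prec M \otimes A$.

By Proposition \ref{prop:comult} (2), there are decreasing subgroups $\Sigma_k$ such that $A \prec L(\Sigma_k)$ and
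\[
A = A' \cap M \prec L\Big(\bigcup_k C_H(\Sigma_k)\Big).
\]
Let $N$ be the amenable radical of $H$. By Lemma \ref{lem:radical}, it contains every $C_H(\Sigma_k)$. Hence $A \prec L(N)$.

On the other hand, $L(N)$ is amenable and regular in $M$. So $L(N) \prec A$ by Proposition \ref{prop:PV}. By Proposition \ref{prop:typeI}, the FC-center $B$ of $N$ has finite index in $N$, and $[B,B]$ is finite. Both $B$ and $[B,B]$ are normal in the ICC group $H$. Therefore $[B,B]$ is trivial and $B$ is abelian.

Suppose that $h \in H$ centralizes a subgroup $B_0$ of finite index in $B$. Since $A \prec L(B_0)$, Lemma \ref{lem:radical} gives $h \in N$. The conjugacy class of $h$ in $N$ is finite, so $h \in B$. Thus every element outside $B$ has infinitely many $B$-conjugates. This means that $L(B)$ is a Cartan subalgebra of $M$, and that $\Lambda = H/B$ acts essentially freely on $K = \widehat B$. The action is ergodic because $M$ is a factor.

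Since $A \prec L(B)$, the two Cartan subalgebras are unitarily conjugate. By \cite{FM}, there is a stable orbit equivalence of index $t$ from the action of $\Gamma$ on $X$ to the action of $\Lambda$ on $K$. Theorem \ref{thm:oe} gives $t = 1$ and an isomorphism $K \cong \T^n$ which identifies the two actions. Its dual is an isomorphism $B \cong \Z^n$ which carries $H/B$ onto $\Gamma$. If $H^2(\Gamma,\Z^n) = 0$, the extension splits.
\end{proof}

\begin{remark}
Theorem \ref{thm:oe} applies to $\Gamma = \SL(n,\Z)$ for all $n \geq 2$. Theorem \ref{thm:main} does not cover this group for $n \geq 3$, because Proposition \ref{prop:PV} is not available for it.
\end{remark}

\section{Examples}\label{sec:ex}
\subsection{Virtually free groups}
For $n = 2$, the necessary condition of Theorem \ref{thm:main} is also sufficient.

\begin{corollary}\label{cor:GL2}
Let $\Gamma \subset \GL(2,\Z)$ be non-amenable, let $H$ be a countable group and let $t>0$. Then $L(H) \cong L(\Z^2 \rtimes \Gamma)^t$ if and only if $t = 1$ and $H$ is an extension of $\Gamma$ by $\Z^2$ which induces the given action.
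\end{corollary}

\begin{proof}
The group $\Gamma$ is admissible and is contained in the hyperbolic group $\GL(2,\Z)$. So Theorem \ref{thm:main} gives one implication.

Conversely, let $H$ be such an extension. Then $L(H)$ is the crossed product $L^\infty(X) \rtimes \Gamma$ twisted by a class in $H^2(\Gamma, \mathcal{U}(L^\infty(X)))$. Every finite subgroup of $\Gamma$ acts freely on $X$. The module $\mathcal{U}(L^\infty(X))$ is therefore coinduced for that subgroup, and its cohomology vanishes in positive degrees. The group $\Gamma$ acts on a tree with finite stabilizers. The associated Mayer--Vietoris sequence \cite[VII.9]{Br} gives $H^2(\Gamma, \mathcal{U}(L^\infty(X))) = 0$.
\end{proof}

\begin{corollary}
Let $n \geq 2$ and let $\Gamma$ be a Zariski dense free subgroup of $\SL(n,\Z)$, or a non-abelian free subgroup of $\GL(2,\Z)$. Then $\Z^n \rtimes \Gamma$ is W$^*$-superrigid.
\end{corollary}

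\begin{proof}
Such a group is admissible, weakly amenable and bi-exact. Its second cohomology vanishes for all coefficients.
\end{proof}

For instance, one may take the subgroup of index $12$ in $\SL(2,\Z)$ generated by $\left(\begin{smallmatrix} 1 & 2 \\ 0 & 1 \end{smallmatrix}\right)$ and $\left(\begin{smallmatrix} 1 & 0 \\ 2 & 1 \end{smallmatrix}\right)$. The full group $\SL(2,\Z)$ behaves slightly differently.

\begin{corollary}
Up to isomorphism, exactly two countable groups $H$ satisfy $L(H) \cong L(\Z^2 \rtimes \SL(2,\Z))$. They are the semidirect product and the unique non-split extension of $\SL(2,\Z)$ by $\Z^2$ which induces the standard action.
\end{corollary}

\begin{proof}
Write $\SL(2,\Z) = C_4 *_{C_2} C_6$. Each of the three cyclic groups $C = \langle s \rangle$ fixes no non-zero vector. So $H^2(C,\Z^2) = 0$ and $H^1(C,\Z^2) = \Z^2/(s-1)\Z^2$. For $C_4$, $C_6$ and $C_2$, the latter group is $\Z/2\Z$, $0$ and $(\Z/2\Z)^2$ respectively.

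The restriction from $C_4$ to $C_2$ is induced by $1+s$. It sends the class of $(1,0)$ to that of $(1,1)$, so it is injective. The Mayer--Vietoris sequence now gives $H^2(\SL(2,\Z),\Z^2) = \Z/2\Z$.

In both extensions, $\Z^2$ is the FC-center of the amenable radical. An isomorphism between the two groups would preserve this subgroup, which is impossible since only one extension splits. Corollary \ref{cor:GL2} completes the proof.
\end{proof}

\subsection{Arithmetic groups with property (T)}
Let $\mathcal{H}$ be the ring of Hurwitz quaternions and let $r \geq 2$. We identify the group of column vectors $\mathcal{H}^{r+1}$ with $\Z^n$, where $n = 4(r+1)$. Let $\Gamma_0 \subset \GL(r+1,\mathcal{H})$ be the stabilizer of the form
\[
|x_1|^2 + \dots + |x_r|^2 - |x_0|^2.
\]
It is an arithmetic lattice in $\Sp(r,1)$. Let $\zeta$ be right multiplication by $(1+i+j+k)/2$. This map commutes with $\Gamma_0$ and satisfies $\zeta^2 - \zeta + 1 = 0$. Let $\Gamma_r$ be the group generated by $\Gamma_0$ and $\zeta$. It contains $\Gamma_0$ with index three.

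\begin{corollary}
For every $r \geq 2$, the arithmetic group $\mathcal{H}^{r+1} \rtimes \Gamma_r$ is ICC, has property {\rm (T)} and is W$^*$-superrigid.
\end{corollary}

\begin{proof}
The group $\Gamma_r$ is weakly amenable and bi-exact, since $\Gamma_0$ is a lattice in a simple Lie group of rank one. By the Borel density theorem we have $S = \Sp(r,1)$, and this group acts irreducibly on $V$. The complexification of $V$ is the sum of two copies of the standard representation $E$ of $\Sp(2r+2,\C)$. Hence
\[
\Sym^2 V \otimes \C = (\Sym^2 E)^{\oplus 3} \oplus \textstyle\bigwedge^2_0 E \oplus \C .
\]
The non-trivial irreducible summands have dimensions $(r+1)(2r+3)$ and $(r+1)(2r+1)-1$. Both exceed $n$, so $\Gamma_r$ is admissible. In particular the semidirect product is ICC, by Lemma \ref{lem:adm} (4).

The central element $\zeta$ acts trivially on $H^2(\Gamma_r, \Z^n)$. But $\zeta - 1 = \zeta^2$ is an automorphism of the module $\Z^n$. So $H^2(\Gamma_r,\Z^n) = 0$, and Theorem \ref{thm:main} gives W$^*$-superrigidity.

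Finally, $\Gamma_r$ has property (T) because $r \geq 2$. By Lemma \ref{lem:adm} (1), it preserves no probability measure on the projective space of $V^*$. Burger's criterion \cite{Bu} shows that the pair $(\Z^n \rtimes \Gamma_r, \Z^n)$ has the relative property (T). Together these facts give property (T) for the semidirect product.
\end{proof}

\end{document}
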